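\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\G{\mathcal{G}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\inter}{int}
\newcommand{\ld}{[\![}
\newcommand{\rd}{]\!]}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Structure of removable sets]{Structure of removable sets for conformal homeomorphisms and continuous Sobolev functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact planar set is conformally removable if and only if it is removable for continuous $W^{1,2}$ functions. As a consequence, conformal removability is a local property, and the union of two conformally removable sets is conformally removable. We also prove that these are exactly the sets for which extremal distances can be computed using only curves that meet the set in at most countably many points, as proposed by D.~Ntalampekos. The latter characterization holds for continuous $W^{1,p}$ functions in $\R^d$ for all $d\geq 2$ and $1<p<\infty$.
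\end{abstract}

\maketitle

\section{Introduction}

In~\cite{AB50} L.~Ahlfors and A.~Beurling proved that three properties of a compact set $K\subset\C$ are equivalent: every conformal embedding of $\hat\C\setminus K$ is a M\"obius map; every holomorphic function on $\hat\C\setminus K$ with finite Dirichlet integral is constant; and extremal distances do not change when the curves meeting $K$ are discarded. In conformal welding and in complex dynamics, however, the map is known in advance to be continuous across $K$, and other notions are needed. The set $K$ is called \emph{conformally removable} if every homeomorphism of $\hat\C$ which is conformal off $K$ is a M\"obius map. It is called \emph{$W^{1,2}$-removable} if
\[
C(\C)\cap W^{1,2}(\C\setminus K)\subset W^{1,2}(\C).
\]
A segment has both of these properties and none of the previous three.

By Weyl's lemma, $W^{1,2}$-removable sets are conformally removable. The sufficient conditions of P.~Jones~\cite{Jones95} and of P.~Jones and S.~Smirnov~\cite{JS00} are obtained in this way. Whether the converse holds is a well-known question (see~\cite{Jones95,JS00,Nt19}), which to our knowledge had been answered only for special classes of sets. For instance, the Sierpi\'nski gasket is shown in~\cite{Nt19} to be nonremovable in both senses, by two separate constructions.

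Our first aim is to prove the converse for all compact sets. This is done in Theorem~\ref{th_main}. It also settles two basic problems on conformal removability discussed in~\cite{JS00,Younsi15}: the property is local, and it is preserved by finite unions, and even by countable unions which are compact (Corollary~\ref{co_union}). The proof shows in addition that every nonremovable set contains a totally disconnected nonremovable compact set.

One then wants a counterpart of the third property of Ahlfors and Beurling. A candidate was introduced by D.~Ntalampekos~\cite{Nt24a}. He calls a set \emph{countably negligible for extremal distances} (CNED) if the modulus of the family of curves joining two disjoint continua does not change when one keeps only the curves meeting the set in at most countably many points. He proved that closed CNED sets are removable. In~\cite{Nt24b} he showed that several known classes of removable sets are CNED, and suggested that the condition is also necessary. We prove that it is (Corollary~\ref{co_cned}). In fact, Theorem~\ref{th_mod} characterizes in this way the removable sets for continuous $W^{1,p}$ functions in $\R^d$, for all $1<p<\infty$. Theorem~\ref{th_main}, on the other hand, is planar: we do not decide whether quasiconformal removability implies $W^{1,d}$-removability when $d\geq3$.

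The proof of Theorem~\ref{th_main} uses a decomposition of a cycle in curves, as in the work of E.~Paolini and E.~Stepanov~\cite{PS13}, who extended Smirnov's decomposition of one-dimensional cycles in curves~\cite{Smirnov94} to metric spaces. They add a coordinate along which the cycle is made to advance. The lifted current is acyclic, so by~\cite{PS12} it splits in curves running from the bottom level to the top one, and its mass controls their lengths. Here the cycle is the flux of a conductivity equation
\[
\operatorname{div}\big(\sigma(z,U)\nabla U\big)=0,
\]
and the potential $t=U(z)$ is a coordinate with a similar role, in that each curve of the decomposition crosses each level once. We let the conductivity $\sigma(z,t)$ depend on this coordinate: $K$ is made insulating, except on a dense family of very thin bands of levels. Since the bands are dense, the resulting conformal map extends continuously to $K$. Since they are thin and are crossed only once, a given continuous function changes very little along the parts of the curves on which $K$ can be crossed. Without the bands one is led to the slit maps of~\cite{AB50}, which need not be continuous. In the plane the curves can be written down explicitly, so we prove the decomposition we need directly. Theorem~\ref{th_mod} is again a statement about currents in a metric space. We show that a normal current with $L^q$ density remains normal when distances are measured only along curves meeting $K$ in countably many points.

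\section{Notation and preliminaries}

Throughout, $d\geq2$, $1<p<\infty$, $q:=p/(p-1)$, and $K\subset\R^d$ is a nonempty compact set. The Lebesgue measure of $E$ is $|E|$, and integrals with no measure indicated are Lebesgue integrals. We identify $\R^2$ with $\C$, and write $z=x+iy$, $D_r:=\{|z|<r\}$ and $D:=D_1$.

Let $A^p(K)$ be the set of continuous compactly supported functions $u\colon\R^d\to\R$ whose restriction to $\R^d\setminus K$ is in $W^{1,p}$. If $|K|=0$, then $\nabla u$ is defined a.e.\ and belongs to $L^p$. The set $K$ is \emph{$W^{1,p}$-removable} if $A^p(K)\subset W^{1,p}(\R^d)$. Such a set has measure zero (Lemma~\ref{lm_null}). By considering products $\varphi u$ with test functions $\varphi$, one sees that the restriction to compact supports is immaterial, and that the following holds for every open $\Omega\subset\R^d$.
\begin{itemize}
\item[(R1)] If $K$ is $W^{1,p}$-removable, $u\in C(\Omega)\cap W^{1,p}_{loc}(\Omega\setminus K)$ and $\nabla u\in L^p_{loc}(\Omega)$, then $u\in W^{1,p}_{loc}(\Omega)$.
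\item[(R2)] If $K\subset\Omega$, $|K|=0$ and $\int\nabla u=0$ for all $u\in A^p(K)$ supported in $\Omega$, then $K$ is $W^{1,p}$-removable.
\end{itemize}

We use the following standard facts on quasiconformal maps (see~\cite[chapters~3 and~5]{AIM09}).
\begin{itemize}
\item[(Q1)] If $\mu\in L^\infty(\C)$ has compact support and $\|\mu\|_\infty<1$, then the equation $F_{\bar z}=\mu F_z$ has a unique solution $F\in W^{1,2}_{loc}(\C)$ with $F(z)=z+O(1/z)$ at infinity. This solution is a quasiconformal homeomorphism of $\C$.
\item[(Q2)] A quasiconformal homeomorphism of $\C$ has a quasiconformal inverse and an a.e.\ positive Jacobian, and satisfies the change of variables formula. Composition with it preserves $W^{1,2}_{loc}$, and the chain rule holds.
\end{itemize}
If a homeomorphism $F$ of $\C$ is holomorphic outside $\bar D$ and $F(z)=z+O(1/z)$, then by the area theorem its Laurent coefficients have modulus at most one. Thus
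\begin{equation}\label{eq_area}
|F(z)-z|\leq \frac{1}{|z|-1}\qquad\text{for }|z|>1,
\end{equation}
and consequently
\begin{equation}\label{eq_incl}
F(D_r)\subset D_{r+1}\quad\text{for }r\geq2,\qquad F^{-1}([-3,3]^2)\subset D_6 .
\end{equation}

A continuous function $w$ on $\C$ is called \emph{monotone} if its oscillation over each disc equals its oscillation over the boundary circle. If also $w\in W^{1,2}_{loc}$, then integrating over concentric circles gives Lebesgue's inequality
\begin{equation}\label{eq_leb}
\big(\osc_{B(z,r)}w\big)^2\log\frac1r\leq 2\pi\int_{B(z,1)}|\nabla w|^2,\qquad 0<r<1.
\end{equation}

A vector field $v$ and an absolutely continuous curve $\theta\colon[a,b]\to\R^d$ define the one-dimensional currents
\[
T_v(f\,dw):=\int f\,\nabla w\cdot v,\qquad \ld\theta\rd(f\,dw):=\int_a^b f(\theta(t))\,(w\circ\theta)'(t)\,dt .
\]
The boundary of $T_v$ is $-\operatorname{div}v$, so $T_v$ is a cycle when $v$ is divergence free.

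For a family $\Gamma$ of curves, $\Mod_p\Gamma$ is the infimum of $\int\rho^p$ over the \emph{admissible} functions, i.e.\ the Borel functions $\rho\geq0$ with $\int_\theta\rho\,ds\geq1$ for all $\theta\in\Gamma$. We denote by $\Gamma(E_0,E_1;Q)$ the family of rectifiable curves in $Q$ joining $E_0$ to $E_1$. A \emph{$K$-curve} is a rectifiable curve whose trace meets $K$ in an at most countable set, and $\Gamma_K(E_0,E_1;Q)$ consists of the $K$-curves in $\Gamma(E_0,E_1;Q)$. The set $K$ is CNED if
\[
\Mod_d\Gamma_K(E_0,E_1;\R^d)=\Mod_d\Gamma(E_0,E_1;\R^d)
\]
for all disjoint continua $E_0$, $E_1$.

\section{Equivalence of conformal and Sobolev removability}

Our main result reads as follows.

\begin{theorem}\label{th_main}
A compact set $K\subset\C$ is conformally removable if and only if it is $W^{1,2}$-removable.
\end{theorem}

We first describe the maps used in the proof. A \emph{conductivity} is a continuous function $\sigma\colon\C\times\R\to(0,1]$, bounded away from zero, with $\sigma(z,t)=1$ for $|z|\geq1$. A \emph{$\sigma$-map} is a quasiconformal homeomorphism $F=U+iV$ of $\C$ such that $F(z)=z+O(1/z)$ and
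\begin{equation}\label{eq_sigma}
v:=(V_y,-V_x)=\sigma(z,U(z))\,\nabla U\qquad\text{a.e.}
\end{equation}
Every conductivity admits a $\sigma$-map by Lemma~\ref{lm_exist}. If $\Omega$ is open and $\sigma=1$ on $\Omega\times\R$, then $F$ is holomorphic in $\Omega$ by Weyl's lemma. In particular, \eqref{eq_area} and~\eqref{eq_incl} apply. Writing $J$ for the Jacobian of $F$ and $\sigma$ for $\sigma(z,U(z))$, we have
\begin{equation}\label{eq_J}
J=\sigma|\nabla U|^2,\qquad |v|^2=|\nabla V|^2=\sigma J\leq J,\qquad \int_E J=|F(E)|
\end{equation}
for every Borel set $E$.

The cycle $T_v$ decomposes in the curves
\[
\theta_s(t):=F^{-1}(t+is),\qquad s\in\R,
\]
which are parameterized by the potential, since $U(\theta_s(t))=t$. The next lemma makes this precise. Its constants do not depend on $\sigma$.

\begin{lemma}\label{lm_decomp}
Let $F$ be a $\sigma$-map, let $w\in C(\C)\cap W^{1,2}(\C)$ be supported in $D$, and let $I=(a,b)$ be a bounded interval. Then
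\begin{equation}\label{eq_decomp}
\int_{\{U\in I\}}f\,\nabla w\cdot v=\int_{-3}^{3}\ld\theta_s|_{[a,b]}\rd(f\,dw)\,ds
\end{equation}
for every bounded Borel function $f$. In particular, $\int\nabla w\cdot v=0$. If moreover $|w(z)-w(z')|\leq\omega(|z-z'|)+\tau$ for all $z,z'$, where $\omega\geq0$ is concave and nondecreasing and $\tau\geq0$, then
\begin{equation}\label{eq_band}
\Big|\int_{\{U\in I\}}\nabla w\cdot v\Big|\leq 6\,\omega\big(5\sqrt{|I|}\big)+6\tau .
\end{equation}
\end{lemma}

\begin{proof}
By (Q2), both $F^{-1}$ and $w\circ F^{-1}$ are continuous and belong to $W^{1,2}_{loc}$. Hence $\theta_s$ and $w\circ\theta_s$ are locally absolutely continuous for a.e.\ $s$. The first column of $(DF)^{-1}$ is $v/J$, so for a.e.\ $(t,s)$
\[
\theta_s'(t)=\frac vJ(\theta_s(t)),\qquad (w\circ\theta_s)'(t)=\frac{\nabla w\cdot v}{J}(\theta_s(t)).
\]
By~\eqref{eq_incl}, $w\circ F^{-1}$ is supported in $D_3$. The change of variables $t+is=F(z)$ therefore gives~\eqref{eq_decomp}. For $f=1$ it reads
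\begin{equation}\label{eq_ends}
\int_{\{U\in I\}}\nabla w\cdot v=\int_{-3}^3\big(w(\theta_s(b))-w(\theta_s(a))\big)\,ds,
\end{equation}
and the choice $I=(-3,3)$ yields $\int\nabla w\cdot v=0$.

To prove~\eqref{eq_band} we may replace $I$ by $I\cap(-3,3)$. The same change of variables, with~\eqref{eq_J} and~\eqref{eq_incl}, gives
\[
\int_{-3}^3\int_{-3}^3|\theta_s'(t)|^2\,dt\,ds=\int_{F^{-1}([-3,3]^2)}\frac{|v|^2}{J}\leq|D_6|=36\pi .
\]
Let $\ell(s)$ be the length of $\theta_s|_{[a,b]}$. By the Cauchy--Schwarz inequality,
\[
\frac16\int_{-3}^3\ell(s)\,ds\leq\frac16\sqrt{6|I|}\sqrt{36\pi}\leq5\sqrt{|I|}.
\]
The integrand on the right of~\eqref{eq_ends} is at most $\omega(\ell(s))+\tau$ in absolute value, and~\eqref{eq_band} follows from Jensen's inequality.
\end{proof}

The dilatations of our maps will not be uniformly bounded. Compactness comes instead from a dense family of levels on which the conductivity equals one.

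\begin{lemma}\label{lm_comp}
Let $K\subset D$ be compact and totally disconnected, and let $r_n\downarrow0$. Let $\{I_j'\}$ be a sequence of nondegenerate compact intervals such that every nonempty open interval contains one of them. Let $\sigma_n$ be conductivities with
\[
\sigma_n(z,t)=1\quad\text{whenever}\quad t\in I_1'\cup\dots\cup I_n'\quad\text{or}\quad\dist(z,K)\geq2r_n,
\]
and let $F_n=U_n+iV_n$ be $\sigma_n$-maps. Then a subsequence of $\{F_n\}$ converges locally uniformly to a homeomorphism $F$ of $\C$ which is holomorphic off $K$ and satisfies $F(z)=z+O(1/z)$.
\end{lemma}

\begin{proof}
{\sc Step 1.} We prove equicontinuity. By~\eqref{eq_incl} and~\eqref{eq_J}, the maps $F_n$ are locally uniformly bounded and their Jacobians $J_n$ are bounded in $L^1_{loc}$. Since $F_n$ is open, $U_n$ and $V_n$ attain their extrema over a closed disc on its boundary. Thus $V_n$ is monotone, and so is the composition of $U_n$ with any nondecreasing continuous function. As $|\nabla V_n|^2\leq J_n$, inequality~\eqref{eq_leb} shows that $\{V_n\}$ is equicontinuous on every disc.

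Let $h_j\colon\R\to I_j'$ be the nearest point projection. For $n\geq j$ we have $\sigma_n(z,U_n(z))=1$ on $\{U_n\in I_j'\}$, and hence
\[
|\nabla(h_j\circ U_n)|^2\leq|\nabla U_n|^2\,\mathbf 1_{\{U_n\in I_j'\}}\leq J_n .
\]
So for each $j$ the sequence $\{h_j\circ U_n\}_n$ is equicontinuous on every disc, again by~\eqref{eq_leb}.

Fix $r\geq2$ and $\eta>0$. Choose $m$ so that every subinterval of $[-r-1,r+1]$ of length $\eta$ contains one of $I_1',\dots,I_m'$. If $z,z'\in D_r$ and $|U_n(z)-U_n(z')|\geq\eta$, then
\[
|h_j(U_n(z))-h_j(U_n(z'))|=|I_j'|\qquad\text{for some }j\leq m .
\]
This bounds $|z-z'|$ from below by a positive number independent of $n$. Hence $\{U_n\}$ is equicontinuous on $D_r$.

{\sc Step 2.} We pass to a subsequence converging locally uniformly to a continuous map $F$. This map is holomorphic in $\C\setminus K$ and satisfies~\eqref{eq_area}. A totally disconnected compact set does not separate the plane, so by Hurwitz's theorem $F$ is injective on $\C\setminus K$.

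Suppose that $F(z)=F(z')=c$. The preimages under $F_n$ of the segments $[F_n(z),F_n(z')]$ are continua containing $z$ and $z'$, and they are uniformly bounded by~\eqref{eq_area}. A subsequence of them converges in the Hausdorff distance to a continuum which contains $z$ and $z'$ and on which $F=c$. This continuum has at most one point outside $K$. Since $K$ is compact and totally disconnected, the continuum is a single point, and $z=z'$. Thus $F$, extended by $F(\infty):=\infty$, is a continuous injection of $\hat\C$ in itself, and hence a homeomorphism.
\end{proof}

We now combine the two lemmata.

\begin{proof}[Proof of Theorem~\ref{th_main}]
{\sc Step 1.} We recall the known implication. Let $K$ be $W^{1,2}$-removable, let $\Omega\subset\C$ be open, and let $f\colon\Omega\to\C$ be continuous, injective and holomorphic off $K$. For every compact $L\subset\Omega$ one has $\int_{L\setminus K}|f'|^2\leq|f(L)|<\infty$. Since $|K|=0$, property (R1) gives $f\in W^{1,2}_{loc}(\Omega)$ with $f_{\bar z}=0$ a.e., so $f$ is holomorphic. Applying this to homeomorphisms of $\hat\C$ normalized to fix $\infty$, we see that $K$ is conformally removable.

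{\sc Step 2.} Conversely, let $K$ be conformally removable. Then $|K|=0$, since otherwise (Q1) with $\mu=\frac12\mathbf 1_K$ would give a homeomorphism which is conformal off $K$ and is not M\"obius. Compact subsets of $K$ are conformally removable, so by Lemma~\ref{lm_cantor} we may assume that $K$ is totally disconnected. These properties are invariant under rotations and dilations. By (R2) it is therefore enough to prove that
\begin{equation}\label{eq_goal}
\int u_x=0\qquad\text{whenever }u\in A^2(K)\text{ and }K\cup\supp u\subset D .
\end{equation}

Fix such a $u$ and an $\varepsilon>0$. Let $\omega$ be a continuous, concave, nondecreasing modulus of continuity of $u$ with $\omega(0)=0$. Enumerate the rationals, and let $I_j$ be an open interval centered at the $j$-th of them, with lengths so small that
\begin{equation}\label{eq_thin}
\sum_j|I_j|\leq\varepsilon,\qquad\sum_j\omega\big(5\sqrt{|I_j|}\big)\leq\varepsilon .
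\end{equation}
Let $I_j'$ be the closed middle half of $I_j$, and set $O_n:=I_1\cup\dots\cup I_n$. Choose continuous functions $\psi_n\colon\R\to[0,1]$ which equal $1$ on $I_1'\cup\dots\cup I_n'$ and vanish outside $O_n$.

Take $r_n\downarrow0$ with $2r_1<\dist(K,\partial D)$, and set $N_n:=\{\dist(\cdot,K)\leq r_n\}$. Gluing $u$ to a smooth approximation of it near $K$ by means of a cutoff function, we obtain $u_n\in C(\C)\cap W^{1,2}(\C)$ with
\[
u_n=u\ \text{ outside }N_n,\qquad\|u_n-u\|_\infty\leq n^{-2}.
\]
We have no uniform bound on $\|\nabla u_n\|_2$, but we may choose $\lambda_n\in(0,1)$ so that
\begin{equation}\label{eq_lambda}
\sqrt{\lambda_n}\,\|\nabla u_n\|_2\leq1/n .
\end{equation}
Let $\zeta_n\colon\C\to[0,1]$ be continuous, equal to $1$ on $N_n$ and to $0$ where $\dist(\cdot,K)\geq2r_n$. Define
\[
\sigma_n(z,t):=1-(1-\lambda_n)\,\zeta_n(z)\,(1-\psi_n(t)).
\]
Let $F_n=U_n+iV_n$ be a $\sigma_n$-map, with Jacobian $J_n$ and with the field $v_n$ given by~\eqref{eq_sigma}.

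{\sc Step 3.} By Lemma~\ref{lm_comp}, along a subsequence the maps $F_n$ converge locally uniformly to a homeomorphism $F(z)=z+O(1/z)$ which is conformal off $K$. All limits below are taken along this subsequence. Since $K$ is conformally removable, $F$ is the identity, and so $V_n\to y$ uniformly on $D$. By~\eqref{eq_J} and~\eqref{eq_incl},
\begin{equation}\label{eq_9pi}
\int_D|v_n|^2\leq\int_DJ_n\leq9\pi .
\end{equation}
Hence $v_n$ converges to $(1,0)$ weakly in $L^2(D)$, and
\begin{equation}\label{eq_lim}
\int\nabla u\cdot v_n\to\int u_x .
\end{equation}

{\sc Step 4.} Set $B_n:=D\cap\{U_n\in O_n\}$. We have $\int\nabla u_n\cdot v_n=0$ by Lemma~\ref{lm_decomp}, and $\nabla u_n=\nabla u$ a.e.\ outside $N_n$. Therefore
\begin{equation}\label{eq_three}
\int\nabla u\cdot v_n=\int_{B_n\cup N_n}\nabla u\cdot v_n-\int_{N_n\setminus B_n}\nabla u_n\cdot v_n-\int_{B_n}\nabla u_n\cdot v_n .
\end{equation}
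We estimate the three terms in turn.

Since $F_n(B_n)\subset O_n\times[-3,3]$, we get $\int_{B_n}|v_n|^2\leq6\varepsilon$ from~\eqref{eq_J} and~\eqref{eq_thin}. Together with~\eqref{eq_9pi} this gives
\[
\Big|\int_{B_n\cup N_n}\nabla u\cdot v_n\Big|\leq\sqrt{6\varepsilon}\,\|\nabla u\|_2+3\sqrt\pi\,\|\nabla u\|_{L^2(N_n)} .
\]
The last norm tends to zero because $|K|=0$.

On $N_n\setminus B_n$ we have $\sigma_n(z,U_n(z))=\lambda_n$, so that $|v_n|^2=\lambda_nJ_n$ there. By~\eqref{eq_lambda} and~\eqref{eq_9pi},
\[
\Big|\int_{N_n\setminus B_n}\nabla u_n\cdot v_n\Big|\leq\frac{3\sqrt\pi}{n}.
\]

Finally, $O_n$ has at most $n$ components. We apply~\eqref{eq_band} to each of them, with $w=u_n$ and $\tau=2n^{-2}$. The function $\ell\mapsto\omega(5\sqrt\ell)$ is nondecreasing and concave and vanishes at zero, so it is subadditive. Thus~\eqref{eq_thin} yields
\[
\Big|\int_{B_n}\nabla u_n\cdot v_n\Big|\leq6\sum_{j\leq n}\omega\big(5\sqrt{|I_j|}\big)+\frac{12}n\leq6\varepsilon+\frac{12}n .
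\]

Inserting these estimates in~\eqref{eq_three} and using~\eqref{eq_lim}, we obtain
\[
\Big|\int u_x\Big|\leq\sqrt{6\varepsilon}\,\|\nabla u\|_2+6\varepsilon .
\]
As $\varepsilon$ is arbitrary, \eqref{eq_goal} follows.
\end{proof}

The theorem transfers to conformal maps properties which are easy to prove for a linear space of functions.

\begin{corollary}\label{co_union}
Let $K\subset\C$ be compact.
\begin{itemize}
\item[(a)] If $K$ is conformally removable and $\Omega\subset\C$ is open, then every continuous injective map $f\colon\Omega\to\C$ which is holomorphic in $\Omega\setminus K$ is holomorphic in $\Omega$.
\item[(b)] If $K$ is a finite or countable union of conformally removable compact sets, then $K$ is conformally removable.
\item[(c)] If $K$ is not conformally removable, then some totally disconnected compact subset of $K$ is not conformally removable.
\end{itemize}
\end{corollary}

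\begin{proof}
Claim (a) follows from Theorem~\ref{th_main} and Step~1 of its proof. Claim (b) follows from the theorem and Lemma~\ref{lm_union}. If $|K|=0$, then (c) follows from the theorem and Lemma~\ref{lm_cantor}. If $|K|>0$, take any totally disconnected compact subset of positive area.
\end{proof}

\section{Characterization of removable sets by curves}

In this section we work in $\R^d$ with an arbitrary exponent $1<p<\infty$. A convex body is a compact convex set with nonempty interior.

\begin{theorem}\label{th_mod}
For a compact set $K\subset\R^d$ the following are equivalent.
\begin{itemize}
\item[(a)] $K$ is $W^{1,p}$-removable.
\item[(b)] For every convex body $Q$ and all disjoint compact sets $E_0,E_1\subset Q$,
\begin{equation}\label{eq_mod}
\Mod_p\Gamma_K(E_0,E_1;Q)=\Mod_p\Gamma(E_0,E_1;Q).
\end{equation}
\item[(c)] For some closed cube $Q$ containing $K$ in its interior, \eqref{eq_mod} holds for each of the $d$ pairs of opposite faces.
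\end{itemize}
Under these conditions \eqref{eq_mod} holds also with $Q=\R^d$.
\end{theorem}

The main implication is (a)$\Rightarrow$(b), and we prepare for it by changing the metric. Assume that $K$ is $W^{1,p}$-removable, so that $|K|=0$. Fix a convex body $Q$, a number $\varepsilon>0$ and a Borel function $\rho\colon Q\to[\varepsilon,\infty]$ in $L^p(Q)$. Set $\Omega:=\inter Q\setminus K$ and
\[
\delta(x,y):=1\wedge\inf\Big\{\int_\theta\rho\,ds\,:\,\theta\text{ is a $K$-curve in $Q$ from $x$ to $y$}\Big\}.
\]
Since $\delta(x,y)\geq1\wedge\varepsilon|x-y|$, this is a distance on $Q$, and Euclidean Lipschitz functions on $Q$ are $\delta$-Lipschitz. A $\delta$-compact set is compact in the Euclidean sense, and the two topologies agree on it. We call a finite signed Borel measure on $Q$ \emph{$\delta$-tight} if it is concentrated on a countable union of $\delta$-compact sets. Such measures may be identified with the signed Radon measures on $(Q,\delta)$.

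\begin{lemma}\label{lm_delta}
The space $(Q,\delta)$ is complete, and the Lebesgue measure on $Q$ is $\delta$-tight. Every $\delta$-Lipschitz function $g$ belongs to $W^{1,p}(\Omega)$, with $|\nabla g|\leq\rho\Lip_\delta g$ a.e.
\end{lemma}

\begin{proof}
Let $\delta(x_k,x_{k+1})<2^{-k}$ for all $k\geq1$. Join $x_k$ to $x_{k+1}$ by a $K$-curve along which the integral of $\rho$ is less than $2^{-k}$. The concatenation of these curves has finite length, so it converges to a point $x\in Q$. With this endpoint added it is still a $K$-curve. Hence $\delta(x_k,x)\leq2^{1-k}$, which proves completeness.

Extend $\rho$ by zero and let $M\rho$ be its maximal function. Let $B$ be a closed ball whose concentric double lies in $\Omega$, and let $x,y\in B$. Consider the broken lines $[x,\xi]\cup[\xi,y]$, where $\xi$ runs over the ball with diameter $[x,y]$. They avoid $K$. In polar coordinates, the average of $\int_{[x,\xi]}\rho\,ds$ over $\xi$ is at most
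\[
C\int_{B(x,|x-y|)}\frac{\rho(\xi)}{|\xi-x|^{d-1}}\,d\xi\leq C'|x-y|\,M\rho(x),
\]
with dimensional constants, and likewise for $y$. Thus
\[
\delta(x,y)\leq C'|x-y|\,(M\rho(x)+M\rho(y)).
\]
Since $M\rho$ is lower semicontinuous, the sets $B\cap\{M\rho\leq k\}$ are compact, and by this inequality they are $\delta$-compact. Countably many of them cover almost all of $Q$.

In particular, a $\delta$-Lipschitz function $g$ is Lebesgue measurable. It is bounded, and $|g(x)-g(y)|\leq\Lip_\delta g\int_{[x,y]}\rho\,ds$ for every segment $[x,y]\subset\Omega$. So it is locally absolutely continuous in $\Omega$ on almost every line of any given direction, with derivative bounded by $\rho\Lip_\delta g$. This gives the last claim.
\end{proof}

The next statement says that a normal current $T_v$ with $v\in L^q$ remains normal, with the same boundary, in the space $(Q,\delta)$.

\begin{proposition}\label{prop_normal}
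Let $v\in L^q(Q;\R^d)$, and let $\mu$ be a finite signed measure on $Q$ such that
\begin{equation}\label{eq_bdry}
\int g\,d\mu=\int_Q\nabla g\cdot v
\end{equation}
for all $g\in C^\infty(\R^d)$. Then $\mu$ is $\delta$-tight, and \eqref{eq_bdry} holds for all $\delta$-Lipschitz $g$.
\end{proposition}

\begin{proof}
Consider the separable Banach space $Z:=C(Q)\times L^p(Q;\R^d)$. Its dual consists of the pairs $(\mu',v')$ of a finite signed measure and a field in $L^q$, acting by
\[
(u,\xi)\mapsto\int u\,d\mu'-\int_Q\xi\cdot v' .
\]
Let $\G\subset Z^*$ be the linear subspace of those pairs for which $\mu'$ is $\delta$-tight and $\int g\,d\mu'=\int_Q\nabla g\cdot v'$ for all $\delta$-Lipschitz $g$. We must show that $(\mu,v)\in\G$.

{\sc Step 1.} We claim that $\G$ is weak* closed. By the Krein--\v Smulian theorem and the separability of $Z$, it suffices to consider sequences. Let $(\mu_n,v_n)\in\G$ converge weak* to $(\mu',v')$. The total variations of $\mu_n$ are bounded. Passing to convex combinations of the tails of the sequence, we may assume by Mazur's lemma that $v_n\to v'$ strongly in $L^q$. For every $\delta$-Lipschitz $g$, Lemma~\ref{lm_delta} gives
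\[
\Big|\int_Q\nabla g\cdot v'-\int g\,d\mu_n\Big|\leq\|\rho\|_p\,\|v'-v_n\|_q\,\Lip_\delta g .
\]
Since $(Q,\delta)$ is complete, Lemma~\ref{lm_meas} provides a $\delta$-tight measure $\mu''$ with
\[
\int g\,d\mu''=\int_Q\nabla g\cdot v'=\lim_n\int g\,d\mu_n
\]
for all such $g$. Taking Euclidean Lipschitz functions $g$, we find that $\mu''=\mu'$. Hence $(\mu',v')\in\G$.

{\sc Step 2.} By Step~1 and the bipolar theorem, it is enough to show that $(\mu,v)$ vanishes on every $(u,\xi)\in Z$ annihilated by $\G$. By Lemma~\ref{lm_delta}, $\G$ contains the pair $(-\operatorname{div}\varphi\,dx,\varphi)$ for every $\varphi\in C_c^\infty(\Omega;\R^d)$. Thus $\nabla u=\xi$ in $\Omega$ in the sense of distributions. As $u$ is continuous and $K$ is removable, (R1) shows that $u\in W^{1,p}(\inter Q)$ with gradient $\xi$. Dilating about an interior point of $Q$ and mollifying, we find $g_k\in C^\infty(\R^d)$ with $(g_k,\nabla g_k)\to(u,\xi)$ in $Z$. The hypothesis now gives $\int u\,d\mu=\int_Q\xi\cdot v$, as required.
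\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_mod}]
Assume (a), and let $m:=\Mod_p\Gamma(E_0,E_1;Q)$. This number is finite, and we may suppose that it is positive. For $g\in C^\infty(\R^d)$ set $\Phi(g):=\min_{E_1}g-\max_{E_0}g$. If $\Phi(g)>0$, then $\mathbf 1_Q|\nabla g|/\Phi(g)$ is admissible. Therefore
\[
\Phi(g)\leq m^{-1/p}\|\nabla g\|_{L^p(Q)}\qquad\text{for all }g\in C^\infty(\R^d).
\]
The left side is superlinear and the right side is sublinear, so the Hahn--Banach theorem gives a linear functional $\Lambda$ lying between them. By the upper bound, $\Lambda(g)=\int_Q\nabla g\cdot v$ for some $v$ with $\|v\|_q\leq m^{-1/p}$. Further, $\Phi(g)$ is the minimum of $\int g\,d(\mu_1-\mu_0)$ over probability measures $\mu_i$ on $E_i$, and these differences form a weak* compact convex set. By the lower bound and the separation theorem, $\Lambda$ is one of them, say $\Lambda=\mu_1-\mu_0$.

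Let $\rho_0\in L^p$ be admissible for $\Gamma_K(E_0,E_1;Q)$, and construct $\delta$ from $\rho:=\rho_0+\varepsilon$. The function $g:=\delta(\cdot,E_0)$ has $\Lip_\delta g\leq1$, vanishes on $E_0$ and equals $1$ on $E_1$. Proposition~\ref{prop_normal} and Lemma~\ref{lm_delta} give
\[
1=\int g\,d(\mu_1-\mu_0)=\int_Q\nabla g\cdot v\leq m^{-1/p}\|\rho_0+\varepsilon\|_{L^p(Q)} .
\]
Letting $\varepsilon\to0$ we get $\int\rho_0^p\geq m$. This proves (b), since the opposite inequality in~\eqref{eq_mod} is trivial. The case $Q=\R^d$ follows by exhausting the space with balls, because for $p>1$ the modulus of an increasing union of families is the limit of their moduli~\cite{Ziemer69}.

Clearly (b) implies (c). Assume (c), with $Q=[0,1]^d$ after a similarity. Let $u\in A^p(K)$ be supported in $\inter Q$, let $t\in\R$, and set $w:=x_i+tu$. Let $\rho$ be a Borel representative of $|\nabla w|$ on $Q\setminus K$, extended by zero. By Fuglede's theorem~\cite{Fuglede57}, all rectifiable curves $\theta$ in $Q$ outside a family of zero $p$-modulus have the following property: on each compact subcurve avoiding $K$, the function $w$ is absolutely continuous in arclength, with derivative bounded by $\rho$.

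Suppose that such a $\theta$ is a $K$-curve joining the faces $\{x_i=0\}$ and $\{x_i=1\}$. Then $w$ takes on $\theta$ all values in $[0,1]$, and only countably many of them are taken at points of $K$. Hence $\int_\theta\rho\,ds\geq1$. The family of all curves joining these faces has modulus $1$, so (c) gives
\[
\int_{Q\setminus K}|e_i+t\nabla u|^p\geq1\qquad\text{for all }t\in\R .
\]
For $t=0$ this shows that $|K|=0$ and that equality holds. Differentiating at $t=0$ we obtain $\int\partial_iu=0$ for every $i$, and (a) follows from (R2).
\end{proof}

In particular, $W^{1,d}$-removable compact sets in $\R^d$ are CNED. In the plane we arrive at the analogue of the theorem of Ahlfors and Beurling.

\begin{corollary}\label{co_cned}
Let $K$ be a compact set in the interior of a closed square $Q\subset\C$. The following are equivalent.
\begin{itemize}
\item[(a)] $K$ is conformally removable.
\item[(b)] $K$ is $W^{1,2}$-removable.
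\item[(c)] $K$ is CNED.
\item[(d)] For both pairs $E_0,E_1$ of opposite sides of $Q$, one has $\Mod_2\Gamma_K(E_0,E_1;Q)=1$.
\end{itemize}
\end{corollary}

\begin{proof}
By Theorems~\ref{th_main} and~\ref{th_mod}, conditions (a), (b) and (d) are equivalent and imply (c). Closed CNED sets are removable for quasiconformal homeomorphisms by~\cite{Nt24a}, and in the plane this is the same as (a) (see~\cite{Younsi15}).
\end{proof}

We end with an application to circle domains, i.e.\ domains in $\hat\C$ whose boundary components are circles or points. Such a domain is \emph{rigid} if every conformal map of it onto a circle domain is M\"obius. Z.-X.~He and O.~Schramm~\cite{HS94} conjectured that rigidity is equivalent to conformal removability of the boundary. K.~Rajala~\cite{Rajala} showed that rigidity does not imply removability. The other implication follows from our results.

\begin{corollary}
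A circle domain which contains $\infty$ and has conformally removable boundary is rigid.
\end{corollary}

\begin{proof}
The boundary is CNED by Corollary~\ref{co_cned}, and circle domains with CNED boundary are rigid by~\cite{Nt23}.
\end{proof}

\appendix

\section{Some facts regarding Sobolev removability}

This appendix contains the three properties of $W^{1,p}$-removability used above. The first is known (see~\cite{Nt19}) and the last is a routine category argument. We include short proofs of both.

\begin{lemma}\label{lm_null}
If $K$ is $W^{1,p}$-removable, then $|K|=0$.
\end{lemma}

\begin{proof}
Let $B$ be an open ball containing $K$. The functions of $A^p(K)$ supported in $\bar B$ form a Banach space with the norm $\|u\|_\infty+\|\nabla u\|_{L^p(B\setminus K)}$. By the closed graph theorem,
\[
\|\nabla u\|_{L^p(B)}\leq C\big(\|u\|_\infty+\|\nabla u\|_{L^p(B\setminus K)}\big)
\]
on this space. Take $u(x):=\varphi(x)\dist(x_1,n^{-1}\Z)$ with $\varphi\in C_c^\infty(B)$, and let $n\to\infty$. This gives $\|\varphi\|_{L^p(B)}\leq C\|\varphi\|_{L^p(B\setminus K)}$. It remains to let $\varphi\to\mathbf 1_K$ in $L^p$.
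\end{proof}

\begin{lemma}\label{lm_cantor}
If $|K|=0$ and $K$ is not $W^{1,p}$-removable, then some totally disconnected compact subset of $K$ is not $W^{1,p}$-removable.
\end{lemma}

\begin{proof}
Call $u\in C(\R^d)$ \emph{singular over} a compact set $L$ if $\varphi u\in A^p(L)$ for all $\varphi\in C^\infty_c(\R^d)$, but $u\notin W^{1,p}_{loc}(\R^d)$. Such a function exists exactly when $L$ is not $W^{1,p}$-removable.

We claim that if $u$ is singular over $L$ and $|L|=0$, then there are a compact set $L'\subset L$ and a function $u'$ singular over $L'$ such that both $u$ and $u'$ are constant on every connected subset of $L'$. To see this, take dense open sets $G_k\subset\R$ with $|G_k|\to0$, and set $\phi_k(t):=\int_0^t\mathbf 1_{\R\setminus G_k}$. Then $\phi_k\circ u\to u$ uniformly. Moreover $|\nabla(\phi_k\circ u)|\leq|\nabla u|$ a.e.\ outside $L$, and hence a.e. If all the functions $\phi_k\circ u$ belonged to $W^{1,p}_{loc}(\R^d)$, they would be bounded in this space, and $u$ would belong to it too. So some $u':=\phi_k\circ u$ does not belong to it. This function is locally constant on the open set $\{u\in G_k\}$, and is therefore singular over
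\[
L':=L\cap\{u\notin G_k\}.
\]
As $\R\setminus G_k$ is totally disconnected, the claim follows.

Apply the claim to a function singular over $K$, and denote the resulting function and set by $u_0$ and $L_0$. For $i=1,\dots,d$, apply it to $u_{i-1}+x_i$, which is singular over $L_{i-1}$, to obtain $u_i$ and $L_i$. On a connected subset of $L_d$ all the functions $u_{i-1}$ and $u_{i-1}+x_i$ are constant, and hence so are all the coordinates. Thus $L_d$ is totally disconnected, while $u_d$ is singular over it.
\end{proof}

\begin{lemma}\label{lm_union}
If a compact set $K$ is a countable union of $W^{1,p}$-removable compact sets $K_j$, then it is $W^{1,p}$-removable.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm_null}, $|K|=0$. Let $u\in A^p(K)$, and let $L\subset K$ be the complement of the largest open set in which $u$ is of class $W^{1,p}_{loc}$. If $L\neq\emptyset$, then Baire's theorem gives an open ball $B$ and an index $j$ with $\emptyset\neq B\cap L\subset K_j$. Then $u\in W^{1,p}_{loc}(B\setminus K_j)$ and $\nabla u\in L^p$, so $u\in W^{1,p}_{loc}(B)$ by (R1). This contradicts the definition of $L$.
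\end{proof}

\section{Auxiliary lemmata from analysis}

The two statements below are essentially classical. The first is a special case of the existence theorem for quasilinear Beltrami equations, which goes back to B.~Bojarski (see~\cite[chapter~8]{AIM09}).

\begin{lemma}\label{lm_exist}
Every conductivity $\sigma$ admits a $\sigma$-map.
\end{lemma}

\begin{proof}
For a real function $w\in C(\bar D)$ set
\[
\nu_w(z):=\frac{1-\sigma(z,w(z))}{1+\sigma(z,w(z))}\quad\text{in }\bar D,\qquad\nu_w:=0\quad\text{elsewhere}.
\]
Then $0\leq\nu_w\leq k$ for some $k<1$ independent of $w$, and $w\mapsto\nu_w$ is continuous in the supremum norms. Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms. The norm of $\mathcal S$ on $L^r$ tends to $1$ as $r\to2$, so we may fix $r>2$ with $k\|\mathcal S\|_{L^r\to L^r}<1$.

The map $h\mapsto\nu_w(1+\overline{\mathcal Sh})$ is a contraction of $L^r(D)$, uniformly in $w$. Its fixed point $h_w$ depends continuously on $w$ and has norm bounded independently of $w$. The function $F_w:=z+\mathcal Ch_w$ belongs to $W^{1,r}_{loc}$ and satisfies
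\[
(F_w)_{\bar z}=\nu_w\overline{(F_w)_z},\qquad F_w(z)=z+O(1/z).
\]
Since $\mathcal C$ is compact from $L^r(D)$ to $C(\bar D)$, the map $w\mapsto\operatorname{Re}F_w|_{\bar D}$ is continuous and has relatively compact range. By Schauder's theorem it has a fixed point $w$.

Write $F_w=F=U+iV$. The real and imaginary parts of $F_{\bar z}=\nu_w\overline{F_z}$ are $V_y=\sigma(z,U)U_x$ and $V_x=-\sigma(z,U)U_y$, which is~\eqref{eq_sigma}. Finally, $F_{\bar z}=\mu F_z$, where $\mu:=\nu_w\overline{F_z}/F_z$ if $F_z\neq0$ and $\mu:=0$ otherwise. So $F$ is a quasiconformal homeomorphism by (Q1).
\end{proof}

The second statement belongs to the theory of uniform measures (see~\cite{Pachl13}).

\begin{lemma}\label{lm_meas}
Let $(X,\delta)$ be a complete metric space with $\delta\leq1$, and let $\mu_n$ be signed Radon measures on $X$ with uniformly bounded total variations. Let $\Lambda$ be a linear functional on $\Lip(X)$ such that
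\[
\Big|\Lambda(g)-\int g\,d\mu_n\Big|\leq\varepsilon_n\Lip g\qquad\text{for all }g\in\Lip(X),
\]
where $\varepsilon_n\to0$. Then $\Lambda$ is represented by a finite signed Radon measure on $X$.
\end{lemma}

\begin{proof}
Let $\hat X$ be the spectrum of the uniform closure of the algebra $\Lip(X)$. It is a compact Hausdorff space containing $X$ as a dense topological subspace. Each $g\in\Lip(X)$ extends continuously to $\hat X$, and we denote the extension by the same letter. The extensions are dense in $C(\hat X)$. Since $|\Lambda(g)|\leq\|g\|_\infty\sup_n|\mu_n|(X)$, the functional $\Lambda$ is represented by a signed Radon measure $\lambda$ on $\hat X$. We show that $\lambda$ is concentrated on a $\sigma$-compact subset of $X$.

Fix $k\geq1$. By density there is an $h\in\Lip(X)$ with $|h|\leq1$ such that $h\lambda-|\lambda|$ has total variation at most $2^{-k}$. For a nonempty finite set $S\subset X$ put $g_S:=1\wedge2^k\delta(\cdot,S)$. Then
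\[
\int g_S\,d|\lambda|\leq2^{-k}+\Lambda(hg_S)\leq2^{-k}+\varepsilon_n(\Lip h+2^k)+\int g_S\,d|\mu_n| .
\]
Choose first $n$, and then, using that $\mu_n$ is Radon, a set $S=S_k$, so that each of the last two terms is at most $2^{-k}$. The closed set
\[
C_k:=\Big\{\xi\in\hat X\,:\,\min_{s\in S_k}\delta(\xi,s)\leq2^{-k}\Big\}
\]
then satisfies $|\lambda|(\hat X\setminus C_k)\leq3\cdot2^{-k}$. Thus $\lambda$ is concentrated on the union over $m$ of the compact sets $\bigcap_{k\geq m}C_k$.

It remains to check that these sets lie in $X$. If $\xi\in\bigcap_{k\geq m}C_k$, choose $s_k\in S_k$ with $\delta(\xi,s_k)\leq2^{-k}$. The triangle inequality extends to $\xi$ by continuity, so $\{s_k\}$ is a Cauchy sequence, and its limit $x\in X$ satisfies $\delta(\xi,x)=0$. In the same way $|g(\xi)-g(x)|\leq\delta(\xi,x)\Lip g=0$ for all $g\in\Lip(X)$. Hence $\xi=x$.
\end{proof}

\end{document}
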